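\documentclass[12pt, reqno]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\avg}{avg}

\title{Absence of infinite cycles in planar random permutations via random signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
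\maketitle

\begin{abstract}
We prove that the Gaussian random permutation of $\Z^2$, the lattice form of Feynman's model of liquid helium, has no infinite cycle at any temperature. The length of a typical cycle has a polynomial tail bound, uniformly in the volume. The same bound holds for hard-core and Poisson point sets in the plane. These results follow from an inequality which controls long cycles by the electrical network of the jump weights.

We also prove that nearest neighbour permutations of $\Z^2$, equivalently double dimers with shared monomers, have no infinite cycle at any temperature. Both proofs attach independent signs to the cycles, as Ray did to exclude bi-infinite double dimer paths on hyperbolic graphs.
\end{abstract}

\section{Introduction and main results}

A spatial random permutation sends each point of a given set to a nearby point. The model goes back to Feynman \cite{F53} and Kikuchi \cite{K54}, for whom long cycles were the signature of superfluid helium. On $\Z^d$ the expected picture, supported by the simulations in \cite{GRU,Betz}, is that infinite cycles appear at low temperature when $d\ge3$ and never appear when $d\le 2$. The case $d=1$ was settled by Biskup and Richthammer \cite{BR}. To our knowledge, for $d=2$ finiteness of the cycles has been proved only at high temperature \cite{GRU,AFGL}. The goal of this article is to prove it at every temperature.

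Let $X$ be a finite set, let $W$ be a symmetric nonnegative matrix indexed by $X$ with positive diagonal, and let $\theta\ge1$. The \textbf{random permutation with weights $W$} has law
\begin{equation}\label{eq:model}
\P(\pi)\ \propto\ \theta^{c(\pi)}\prod_{x\in X}W(x,\pi(x)),
\end{equation}
where $c(\pi)$ is the number of cycles. The usual model has $\theta=1$. We write $\gamma_x$ for the cycle containing $x$ and $|\gamma_x|$ for its number of points. Our main example is $W(x,y)=w(x-y)$ with
\begin{equation}\label{eq:w}
w(z)=e^{-\alpha|z|^p},\qquad \alpha>0,\quad 0<p\le2 .
\end{equation}
The \textbf{Gaussian} case $p=2$ is Feynman's, and there $\alpha$ is proportional to the temperature. On the torus $\T_L=(\Z/L\Z)^2$ we use the periodized weight $w_L(z)=\sum_{k\in\Z^2}w(z+Lk)$ and call the law $\P_L$. To take limits, we represent each jump by a shortest vector in $\Z^2$ and extend periodically.

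\begin{thm}\label{thm:main}
Let $w$ be as in \eqref{eq:w} and let $\theta\ge1$. There exist $C,c>0$ such that for all $L,n\ge1$,
$$
\P_L(|\gamma_0|\ge n)\le Cn^{-c}.
$$
The measures $\P_L$ are tight. Every subsequential limit as $L\to\infty$ satisfies the same bound and is supported on permutations of $\Z^2$ with no infinite cycle.
\end{thm}

The simulations of Betz \cite{Betz} indicate a Kosterlitz--Thouless phase for small $\alpha$, so we do not expect a bound better than a power of $n$. The lattice plays no special role in the proof.

\begin{thm}\label{thm:points}
Let $W(x,y)=w(x-y)$ with $w$ as in \eqref{eq:w}, and let $\theta\ge1$. There exist $C,c>0$ such that the following hold for all $n\ge1$.
\begin{enumerate}
\item[a.] If $X\subset\R^2$ is finite and its points are at mutual distance at least $1$, then
$$\sum_{x\in X}\P(|\gamma_x|\ge n)\le C|X|n^{-c}.$$
\item[b.] Let $X$ be a Poisson process of intensity $1$ in a bounded Borel set $\Lambda\subset\R^2$, and sample $\pi$ from \eqref{eq:model} given $X$. The expected number of points in cycles of length at least $n$ is at most $C\,\mathrm{area}(\Lambda)\,n^{-c}$.
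\end{enumerate}
\end{thm}

Other spacings and intensities are covered by rescaling $\alpha$. Item a.\ includes subsets of $\Z^2$ with the identity as boundary condition. Being uniform in $X$, it also survives averaging over any hard-core law for the positions. This should be compared with the ideal gas, where the positions are integrated out freely and the cycle lengths can be computed by Fourier analysis \cite{BU,EP}. That computation is not available when the positions are fixed or interact.

The reason behind both theorems is recurrence. Call $W$ \textbf{completely positive} if $W=KK^{\mathsf T}$ for some rectangular matrix $K$ with nonnegative entries. The weights above have this property, and so do symmetric heat kernels. Replacing $W(x,y)$ by $W(x,y)/\sqrt{W(x,x)W(y,y)}$ does not change \eqref{eq:model}, so we may assume that the diagonal entries are $1$. For $x\in B\subset X$, define the \textbf{effective conductance}
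$$
\mathcal C(x,B)=\min\Big\{\frac12\sum_{y,z}W(y,z)(u_y-u_z)^2:\ u_x=1,\ u=0\text{ outside }B\Big\}.
$$

\begin{thm}\label{thm:network}
If $W$ is completely positive with unit diagonal and $\theta\ge1$, then for all $n\ge4$,
$$
\sum_{x\in X}\P(|\gamma_x|\ge n)\le 131\,\theta\sum_{x\in X}\min_{B\ni x}\Big(\mathcal C(x,B)+\frac{|B|}{n}\Big).
$$
\end{thm}

The other standard lattice model is the \textbf{nearest neighbour permutation}. Here $\theta=1$, $W(x,x)=1$, $W(x,y)=\lambda$ for adjacent $x,y$, and all other weights vanish. On an even torus this matrix is not even positive semidefinite when $\lambda>1/4$, so we need a second argument.

\begin{thm}\label{thm:nn}
Let $\lambda>0$ and let $\P$ be any subsequential limit of the nearest neighbour permutations of $\T_L$, as $L\to\infty$ along even integers. Then $\P$-almost surely every cycle is finite.
\end{thm}

The closest earlier work is the Mermin--Wagner theorem of Taggi and Wu \cite{TW}. For a class of two-dimensional loop models which includes nearest neighbour permutations, they show that two distant vertices are unlikely to lie on the same loop. A two-point estimate does not by itself exclude infinite cycles, as there could be infinitely many of them, each of density zero. For nearest neighbour jumps, planarity removes this possibility (Lemma \ref{lem:oneline}). A two-point estimate that is uniform in the volume would then give another way to finish the proof of Theorem \ref{thm:nn}, although we do not use one. For the weights \eqref{eq:w} the cycles cross each other, and this possibility is the main difficulty. Criteria for the presence and absence of long-range order with general weights were recently given by Klippel, Taggi and Wu \cite{KTW}. For long-range order in dimensions $d\ge3$ see also \cite{T22}.

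\subsection{Outline of the proof}
Our starting point is Ray's proof \cite{Ray} that double dimers on hyperbolic Temperleyan graphs have no bi-infinite path. In that model the loops and paths carry independent fair signs, which add up to a height function. A bi-infinite path shows one and the same sign to places that are far apart, and this contradicts a decorrelation estimate obtained from a second description of the model. We follow this plan twice. The second description in \cite{Ray} is the winding of spanning trees. Permutations have no such description, and we have to supply substitutes.

In Section \ref{sec:field} we give each cycle an independent sign and apply a field of strength $\eps$ to the signs. A cycle much longer than $1/\eps$ aligns with the field. So a positive density of points in long cycles raises the free energy by order $\eps$, however many cycles share these points. This way of detecting infinite cycles is known for the quantum Heisenberg model \cite{Toth,GUW}. On the other hand, the two signs can be identified with the two components of a complex Gaussian field, and then $\eps$ breaks a continuous symmetry. We bound the response by the complex rotation of McBryan and Spencer \cite{MS}. We rotate the independent variables which generate the field, rather than the field itself. Complete positivity then turns the error into the partition function of another random permutation, which we compare with the original one.

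In Section \ref{sec:nn} the permutation is a double dimer configuration on a randomly diluted lattice, and the signs are the orientations of the cycles. As in \cite{Ray}, we distinguish cases according to the number of bi-infinite paths. Two or more are excluded by the argument of Burton and Keane. A single path would centre the height function strictly between two integers. We exclude this with a decorrelation estimate, which comes from exchanging doubled edges with pairs of fixed points.

\section{Background}

\subsection{Completely positive weights}\label{sec:cp}
The completely positive matrices indexed by $X$ form a closed convex cone \cite{BSM}. Hence any matrix of the form $\int k_x(u)k_y(u)\,du$ with $k_x\ge0$ is completely positive. This applies to the Gaussian weight on any finite $X\subset\R^2$, since
$$
e^{-\alpha|x-y|^2}=\frac{4\alpha}{\pi}\int_{\R^2}e^{-2\alpha|x-u|^2}e^{-2\alpha|y-u|^2}\,du .
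$$
For $p<2$ the function $t\mapsto e^{-\alpha t^{p/2}}$ is completely monotone, so by Bernstein's theorem \eqref{eq:w} is a mixture of Gaussian weights. Periodizing both factors of the integrand and integrating over $(\R/L\Z)^2$ treats $w_L$. Finally, complete positivity is preserved by normalizing the diagonal and by passing to a principal submatrix.

\subsection{Permutations and Gaussian fields}
Let $W$ be a real positive semidefinite matrix. Let $\phi=(\phi_x)_{x\in X}$ be the complex Gaussian vector whose real and imaginary parts are independent and centred, each with covariance $W/2$. For $0\le\eps\le1/2$ put
$$
U(z)=|z|^2+\eps\re (z^2)=(1+\eps)(\re z)^2+(1-\eps)(\im z)^2,\qquad Z_\eps(W)=\E\prod_{x\in X}U(\phi_x).
$$
Wick's formula gives the standard identity (see \cite{MM})
$$
\E\prod_{x\in A}(\re\phi_x)^2=\sum_{\pi\in\mathrm{Sym}(A)}2^{-c(\pi)}\prod_{x\in A}W(x,\pi(x)),\qquad A\subset X,
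$$
and the same holds for the imaginary part. Expanding the product in $Z_\eps$, we obtain
\begin{equation}\label{eq:wick}
Z_\eps(W)=\sum_{\pi}\ \prod_{x}W(x,\pi(x))\prod_{\gamma\text{ cycle of }\pi}\frac{(1+\eps)^{|\gamma|}+(1-\eps)^{|\gamma|}}2 .
\end{equation}
Write $Z^x_\eps(W)$ for the same quantity with $x$ deleted from $X$. If the entries of $W$ are nonnegative and $W(x,x)\ge1$, then keeping only the permutations which fix $x$ shows that
\begin{equation}\label{eq:delete}
Z^x_\eps(W)\le Z_\eps(W).
\end{equation}

The case $\theta>1$ will be reduced to $\theta=1$ by \textbf{thinning}. Retain each cycle independently with probability $1/\theta$, and let $Y$ be the union of the retained cycles. A retained cycle has weight $1$ in place of $\theta$. So given $Y$, the permutation $\pi|_Y$ has the law $\P_Y$ defined by \eqref{eq:model} on $Y$ with $\theta=1$. For any event $A$ which depends only on the oriented cycle $\gamma_x$, it follows that
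\begin{equation}\label{eq:thin}
\P(A)=\theta\,\E\big(1_{x\in Y}\,\P_Y(A)\big).
\end{equation}

\begin{lemma}\label{lem:jump}
If $W$ is completely positive with unit diagonal, then $\P(\pi(x)=y)\le\theta W(x,y)$.
\end{lemma}
\begin{proof}
We may assume that $x\ne y$ and, by \eqref{eq:thin}, that $\theta=1$. By Wick's formula for complex Gaussian variables,
$$
Z_0\,\P(\pi(x)=y)=W(x,y)\,\E\Big(\bar\phi_x\phi_y\prod_{z\ne x,y}|\phi_z|^2\Big)\le W(x,y)\,\frac{Z_0^x+Z_0^y}2 .
$$
Now use \eqref{eq:delete}.
\end{proof}

\subsection{Invariant processes}\label{sec:invariant}
We use two standard facts about a finite-valued random field on $\Z^2$ whose law is invariant under a finite-index group of translations.
\begin{enumerate}
\item[(F1)] Every invariant random variable is almost surely equal to a tail measurable one \cite[Proposition 14.9]{Geo}. Consequently it is almost surely unchanged by any map which alters finitely many coordinates and sends the law to an absolutely continuous one.
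\item[(F2)] If the field is a site percolation, then almost surely no cluster has three infinite components after the removal of a finite set. This is the counting argument of Burton and Keane \cite{BK}, see also \cite[Chapter 7]{LP}.
\end{enumerate}

\section{Long cycles and the response to a field}\label{sec:field}
Throughout this section $W$ is completely positive with unit diagonal. For $a:X\to[0,\infty)$ put
$$
\cE(a)=\sum_{x,y\in X}W(x,y)\big(\cosh(a_x-a_y)-1\big).
$$
Theorems \ref{thm:main}, \ref{thm:points} and \ref{thm:network} are consequences of the following inequality.

\begin{prop}\label{prop:main}
For $\theta\ge1$ and $n\ge4$,
\begin{equation}\label{eq:main}
\sum_{x\in X}\P(|\gamma_x|\ge n)\le12\,\theta\sum_{o\in X}\ \inf_{a\ge0}\ \exp\Big(-a_o+2\cE(a)+\frac4n\sum_{x\in X}(e^{a_x}-1)\Big).
\end{equation}
\end{prop}

\subsection{Signs on the cycles}
Let $\theta=1$. Give the cycles independent fair signs, and let $\sigma_x$ be the sign of $\gamma_x$. Then \eqref{eq:wick} says that $Z_\eps/Z_0=\E\prod_x(1+\eps\sigma_x)$.

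\begin{lemma}\label{lem:lower}
If $\theta=1$, $n\ge4$ and $\eps=2/n$, then
$$
\log\frac{Z_\eps}{Z_0}\ge\frac\eps3\sum_x\P(|\gamma_x|\ge n).
$$
\end{lemma}
\begin{proof}
Let $F(\ell)=\frac12((1+\eps)^\ell+(1-\eps)^\ell)$, so that $Z_\eps/Z_0=\E\prod_\gamma F(|\gamma|)$. We have $F\ge1$ by convexity. For $\ell\ge n$ we have $\ell\eps/2\ge1$, and so
$$
\log F(\ell)\ge\ell\log(1+\eps)-\log2\ge\ell\eps\Big(\frac34-\frac{\log2}2\Big)\ge\frac{\ell\eps}3 .
$$
The lemma follows from Jensen's inequality.
\end{proof}

For an upper bound we use
\begin{equation}\label{eq:derivative}
\frac{d}{d\eps}\log Z_\eps=\sum_{o\in X}m_o(\eps),\qquad m_o(\eps):=\frac1{Z_\eps}\E\Big(\re(\phi_o^2)\prod_{x\ne o}U(\phi_x)\Big).
\end{equation}

\subsection{A Mermin--Wagner estimate}
We first show that a small increase in the weights has a small effect. It is important that the increase is measured additively.

\begin{lemma}\label{lem:compare}
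Let $\tilde W$ be real and positive semidefinite, and suppose that $D=\tilde W-W$ has nonnegative entries. Then for $0\le\eps\le1/2$,
$$
Z_\eps(\tilde W)\le Z_\eps(W)\exp\Big(2\sum_{x,y}D(x,y)\Big).
$$
\end{lemma}
\begin{proof}
For $t\in[0,1]$ the matrix $W_t=W+tD$ is positive semidefinite and satisfies \eqref{eq:delete}. Regard $U$ as a function on $\R^2$. It satisfies $\Delta U=4$ and $|\nabla U|^2\le4(1+\eps)U\le6U$. Gaussian interpolation gives
$$
\frac d{dt}Z_\eps(W_t)=\sum_xD(x,x)Z^x_\eps(W_t)+\frac14\sum_{x\ne y}D(x,y)\,\E\Big(\nabla U(\phi_x)\cdot\nabla U(\phi_y)\prod_{z\ne x,y}U(\phi_z)\Big),
$$
where $\phi$ is the field associated with $W_t$. The scalar product is at most $3(U(\phi_x)+U(\phi_y))$, and $U\ge0$. So the expectation is at most $3(Z^x_\eps(W_t)+Z^y_\eps(W_t))\le6Z_\eps(W_t)$. Hence $\frac d{dt}\log Z_\eps(W_t)\le2\sum_{x,y}D(x,y)$.
\end{proof}

\begin{lemma}\label{lem:MW}
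For $0\le\eps\le1/2$, $o\in X$ and $a:X\to[0,\infty)$,
$$
m_o(\eps)\le4\exp\Big(-a_o+2\cE(a)+2\eps\sum_x(e^{a_x}-1)\Big).
$$
\end{lemma}
\begin{proof}
Write $W=KK^{\mathsf T}$, where $K=(K_{xu})$ is nonnegative and has no zero column. We realize the field as $\phi_x=\sum_uK_{xu}\xi_u$, with independent standard complex Gaussian variables $\xi_u$. Put
$$
\kappa_u=\sum_yK_{yu},\qquad b_u=\frac1{\kappa_u}\sum_yK_{yu}a_y,\qquad s_{xu}=\frac{b_u-a_x}2,
$$
$$
p_x=\sum_uK_{xu}e^{s_{xu}}\xi_u,\qquad q_x=\sum_uK_{xu}e^{-s_{xu}}\xi_u .
$$

\textbf{Step 1: rotation.} Recall that $\E(\xi_u^j\bar\xi_u^{\,l})=j!\,1_{j=l}$. Hence the expectation of a polynomial in $\xi,\bar\xi$ is unchanged by the substitution $\xi_u\mapsto e^{b_u/2}\xi_u$, $\bar\xi_u\mapsto e^{-b_u/2}\bar\xi_u$. This substitution turns $\phi_x$ into $e^{a_x/2}p_x$ and $\bar\phi_x$ into $e^{-a_x/2}\bar q_x$. Applying it to $\bar\phi_o^{\,2}\prod_{x\ne o}U(\phi_x)$, we get
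\begin{equation}\label{eq:rotated}
Z_\eps m_o\le e^{-a_o}\,\E\Big(|q_o|^2\prod_{x\ne o}\Big|p_x\bar q_x+\frac\eps2\big(e^{a_x}p_x^2+e^{-a_x}\bar q_x^{\,2}\big)\Big|\Big).
\end{equation}

\textbf{Step 2: removing the absolute values.} Define
$$
Q_x=\tfrac12(|p_x|^2+|q_x|^2)+\eps\re(p_xq_x),\qquad\text{so that}\qquad |p_x|^2+|q_x|^2\le4Q_x .
$$
Choose $\mu\in[0,1)$ with $\eps=2\mu/(1+\mu^2)$. Dropping the index $x$,
$$
\Big|p\bar q+\frac\eps2(p^2+\bar q^{\,2})\Big|=\frac{|p+\mu\bar q|\,|\bar q+\mu p|}{1+\mu^2}\le\frac{|p+\mu\bar q|^2+|\bar q+\mu p|^2}{2(1+\mu^2)}=Q .
$$
Restoring the factors $e^{\pm a_x}$ adds at most $\frac\eps2(e^{a_x}-1)(|p_x|^2+|q_x|^2)\le2\eps(e^{a_x}-1)Q_x$. So \eqref{eq:rotated} gives
\begin{equation}\label{eq:Q}
Z_\eps m_o\le4\exp\Big(-a_o+2\eps\sum_x(e^{a_x}-1)\Big)\,\E\prod_{x\in X}Q_x .
\end{equation}

\textbf{Step 3: back to permutations.} Expanding and symmetrizing in $u,v$,
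$$
Q_x=\sum_{u,v}K_{xu}K_{xv}\Big(\cosh(s_{xu}+s_{xv})\,\xi_u\bar\xi_v+\frac\eps2\cosh(s_{xu}-s_{xv})\,(\xi_u\xi_v+\bar\xi_u\bar\xi_v)\Big).
$$
Since $\cosh$ is even and log-convex, $\cosh(s\pm s')\le\sqrt{\cosh2s\,\cosh2s'}$. Put
$$
\tilde K_{xu}=K_{xu}\sqrt{\cosh(b_u-a_x)},\qquad\tilde W=\tilde K\tilde K^{\mathsf T}.
$$
As a polynomial in $\xi,\bar\xi$, the form $Q_x$ has nonnegative coefficients, each at most the corresponding coefficient of $U(\sum_u\tilde K_{xu}\xi_u)$. Every monomial has nonnegative expectation, so
$$
\E\prod_xQ_x\le Z_\eps(\tilde W).
$$
The entries of $\tilde W-W$ are nonnegative. By the inequality of arithmetic and geometric means, followed by Jensen's inequality for the average defining $b_u$,
\begin{align*}
\sum_{x,y}(\tilde W-W)(x,y)&\le\sum_u\sum_x\kappa_uK_{xu}\big(\cosh(b_u-a_x)-1\big)\\
&\le\sum_u\sum_{x,y}K_{xu}K_{yu}\big(\cosh(a_y-a_x)-1\big)=\cE(a).
\end{align*}
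Lemma \ref{lem:compare} now gives $Z_\eps(\tilde W)\le e^{2\cE(a)}Z_\eps(W)$. Inserting this in \eqref{eq:Q} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
For $\theta=1$, integrate \eqref{eq:derivative} over $[0,2/n]$, bound $m_o$ by Lemma \ref{lem:MW}, and compare with Lemma \ref{lem:lower}. For $\theta>1$, apply this case to $\P_Y$ and use \eqref{eq:thin}. Restricting $a$ to a set $Y\ni o$ can only decrease the exponent in \eqref{eq:main}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:points} and \ref{thm:network}}
It remains to choose the test function $a$. We use that $\cosh(st)-1\le s^2(\cosh t-1)$ for $|s|\le1$, which is clear from the power series.

\begin{proof}[Proof of Theorem \ref{thm:network}]
Fix $o\in B$ and put $\eta=2\mathcal C(o,B)+4|B|/n$. Let $u:X\to[0,1]$ attain $\mathcal C(o,B)$ and take $a=tu$ with $t\ge0$. Then $\cE(a)\le e^t\mathcal C(o,B)$, so the exponent in \eqref{eq:main} is at most $-t+\eta e^t$. If $\eta\le1$ we take $e^t=1/\eta$, and otherwise we take $a=0$. In both cases the infimum is at most $e\eta$. Finally, $48e<131$.
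\end{proof}

Now let $X$ be a subset of the plane or of a flat torus, with distance $|x-y|$. Put $v_x=\sum_yW(x,y)|x-y|^2$. For $A\ge1$, call $o\in X$ \textbf{$(A,r)$-regular} if
\begin{equation}\label{eq:regular}
\sum_{x:\,|x-o|\le s}(1+v_x)\le As^2\qquad\text{for all }s\in\{r,2r,4r,\dots\}.
\end{equation}

\begin{lemma}\label{lem:plane}
Let $n\ge256$ and let $N$ be the number of points which are not $(A,n^{1/8})$-regular. Then
$$
\sum_x\P(|\gamma_x|\ge n)\le12\,\theta\big(e^{2A}n^{-1/(768A)}|X|+N\big).
$$
\end{lemma}
\begin{proof}
For an irregular point take $a=0$. For a regular point $o$, put $r=n^{1/8}\ge2$, $\delta=1/(48A)$ and
$$
\rho_x=\max(|x-o|,r),\qquad a_x=\delta\max\big(\log(r^2/\rho_x),0\big).
$$
Suppose that $\rho_x\le\rho_y$. Then $a_x=a_y$ if $\rho_x\ge r^2$, and in any case $|a_x-a_y|\le\delta\log(1+|x-y|/\rho_x)$. Since $\cosh(\log(1+t))-1\le t^2/2$ for $t\ge0$, we get
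$$
\cE(a)\le\delta^2\sum_{x:\,\rho_x<r^2}\frac{v_x}{\rho_x^2}\le12A\delta^2\log r .
$$
Indeed, each shell $2^jr\le\rho_x<2^{j+1}r$ contributes at most $4A$ to the sum, and at most $3\log r$ shells are needed. Also $e^{a_x}\le r$, and $a$ is supported on at most $4Ar^4$ points. So the last term of the exponent in \eqref{eq:main} is at most $16Ar^{-3}\le2A$. As $a_o=\delta\log r$, the whole exponent is at most $2A-\frac\delta2\log r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $W(x,y)=w_L(x-y)/w_L(0)$, which is completely positive by Section \ref{sec:cp}. Since $w_L(0)\ge1$, we have $v_x\le\sum_{z\in\Z^2}|z|^2w(z)$. So every point is regular, with $A$ independent of $L$ and $n$. Lemma \ref{lem:plane} and translation invariance give the bound.

By Lemma \ref{lem:jump}, the jumps into and out of each vertex are tight. Hence the measures are tight and every limit is supported on bijections of $\Z^2$. The event $\{|\gamma_0|\ge n\}$ is both open and closed in the product topology, so the bound passes to the limit. Thus $\gamma_0$ is almost surely finite, and by translation invariance so is every cycle.
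\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}]
In item a., every point is regular with $A$ depending only on $w$, and Lemma \ref{lem:plane} applies.

For item b., extend $X$ to a Poisson process in the plane, which only increases the sums in \eqref{eq:regular}. The function $|z|^2w(z)$ is bounded and integrable. So by the Mecke formula, after a point is added at $o$, the sum in \eqref{eq:regular} has mean and variance at most $C_0s^2$ for $s\ge1$, where $C_0\ge1$ depends only on $w$. Take $A=2C_0$. By Chebyshev's inequality and a union bound over $s$, the added point fails to be $(A,r)$-regular with probability $O(r^{-2})$. Applying the Mecke formula again, $\E N\le C\,\mathrm{area}(\Lambda)n^{-1/4}$, and Lemma \ref{lem:plane} completes the proof.
\end{proof}

\begin{remark}
The model on $\T_L$ is sometimes defined by inserting the torus distance in \eqref{eq:w}. This amounts to conditioning every jump under $\P_L$ to use a prescribed shortest term of the sum defining $w_L$. By Lemma \ref{lem:jump}, the excluded event has probability at most $\theta L^2\sum_{|z|\ge L/2}w(z)$, which tends to $0$. The two definitions therefore have the same limits.
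\end{remark}

\section{Nearest neighbour permutations and double dimers}\label{sec:nn}
In this section $\P_L$ is the nearest neighbour model on an even torus, and $\P$ is a subsequential limit. It is a translation invariant law on permutations of $\Z^2$. We call an infinite cycle a \textbf{line}.

\subsection{Height function and decorrelation}
Colour the vertices black and white as on a chessboard. Let $S$ be the set of fixed points of $\pi$. Let $M$ consist of the edges $\{x,\pi(x)\}$ with $x\notin S$ white, and let $M'$ consist of those with $x\notin S$ black. On the torus this is a bijection between permutations and triples $(S,M,M')$ in which $M,M'$ are dimer covers of $\T_L\setminus S$. The weight is $\lambda^{|\T_L\setminus S|}$. So under $\P_L$, the covers $M$ and $M'$ are independent and identically distributed given $S$.

In the plane, $M\cap M'$ consists of the cycles of length two. The set $M\Delta M'$ consists of the longer cycles and the lines, which are disjoint simple curves oriented by $\pi$. The \textbf{height function} $H$ is the integer-valued function on faces, defined up to an additive integer, which increases by $1$ when one of these curves is crossed from right to left. Its increment across an edge $e$ is $\pm(1_{e\in M}-1_{e\in M'})$, with a sign that does not depend on $\pi$.

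Let $\cI$ be the sigma algebra of events invariant under the translations which preserve the colours. The next lemma plays the role of the decorrelation estimate in \cite{Ray}. Its proof treats $S$ as a noisy observation of $M\cap M'$, in the spirit of the decoupling arguments used in Bayesian inference \cite{Mon}.

\begin{lemma}\label{lem:positive}
Let $g$ be a complex function of a set of edges which depends on finitely many coordinates. Then $\E\big(g(M)\overline{g(M')}\mid\cI\big)\in[0,\infty)$ almost surely under $\P$.
\end{lemma}
\begin{proof}
Below, $\avg$ is the average over the colour-preserving translations in $[-R,R]^2$. We first work under $\P_L$, with $L$ large compared to $R$. Constants do not depend on $L$ or $R$.

Let $A$ be a finite set of disjoint edges, with vertex set $V(A)$. Put $I_x=1_{A+x\subset M}$, $I'_x=1_{A+x\subset M'}$ and
$$
D_x=I_xI'_x-\lambda^{2|A|}\,1_{V(A)+x\subset S}.
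$$
Replacing the transpositions on $A+x$ by fixed points is a bijection from $\{I_xI_x'=1\}$ to $\{V(A)+x\subset S\}$, and it divides the weight by $\lambda^{2|A|}$. If $V(A)+y$ is disjoint from $V(A)+x$, this does not affect $D_y$, and so $\E_L(D_xD_y)=0$. Since $I_xI_x'-D_x$ is a function of $S$,
$$
\E_L\Var\big(\avg_xI_xI'_x\mid S\big)\le\E_L\big(\avg_xD_x\big)^2\le CR^{-2}.
$$
Let $p_x=\E_L(I_x\mid S)$ and $\Gamma^A_{xy}=\Cov(I_x,I_y\mid S)$. By conditional independence,
$$
\Var\big(\avg_xI_xI'_x\mid S\big)=\avg_{x,y}\big((\Gamma^A_{xy})^2+2\Gamma^A_{xy}p_xp_y\big)\ge\avg_{x,y}(\Gamma^A_{xy})^2,
$$
where we used that a covariance matrix is positive semidefinite. Hence $\E_L\avg_{x,y}|\Gamma^A_{xy}|\le C/R$. This also holds if the edges of $A$ are not disjoint, as then $I_x=0$.

The conditional covariance of the translates by $x$ and $y$ of $1_{A\subset M}1_{A'\subset M'}$ is at most $|\Gamma^A_{xy}|+|\Gamma^{A'}_{xy}|$ in absolute value. The function $g(M)\overline{g(M')}$ is a finite linear combination of such products. Writing $g_x$ for the translates of $g$, we conclude that $J_R=\avg_xg_x(M)\overline{g_x(M')}$ satisfies
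$$
\E_L\big|J_R-\E_L(J_R\mid S)\big|^2\le C/R,\qquad \E_L(J_R\mid S)=\avg_x\big|\E_L(g_x(M)\mid S)\big|^2\ge0 .
$$
Thus $\E_L\operatorname{dist}(J_R,[0,\infty))^2\le C/R$. This inequality concerns finitely many coordinates, so it holds under $\P$. Let $R\to\infty$ and apply the ergodic theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nn}}
We begin with the number of lines. The corresponding statement for the loop $O(n)$ model on the hexagonal lattice is in \cite{CGHP}.

\begin{lemma}\label{lem:oneline}
$\P$-almost surely there is at most one line.
\end{lemma}
\begin{proof}
Let $\tau=\pm(-1)^H$, with an independent fair choice of the global sign. This is a translation invariant spin field on the faces, whose domain walls are $M\Delta M'$. Clusters are taken with respect to adjacency across edges. The faces touching a line from one side lie in a single infinite cluster, and no cluster crosses a line. So two lines force at least three infinite clusters. By symmetry it is enough to show that the number $N_+$ of infinite $+$ clusters is at most $1$.

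Let $B$ be a square of faces with side at least $3$. Define $T\tau$ by setting all spins in $B$ to $+$, except that a corner face is set to $-$ if both of its neighbours outside $B$ are $-$. Around each vertex of $B$, some two adjacent faces then have equal spins. So every vertex still has degree $0$ or $2$ in the domain walls. Moreover, the $+$ faces of $B$ are connected, and every $+$ face adjacent to $B$ is joined to them.

We claim that the law of $T\tau$ is absolutely continuous with respect to that of $\tau$. On a large torus, define $\tau$ in any fixed box around $B$ by giving a fair spin to a reference face outside $B$. We realize $T$ as a map on permutations. First replace all transpositions touching $B$ by fixed points. Then change the domain walls as prescribed, fix the vertices left uncovered, and orient the resulting cycles that touch $B$ by some fixed rule. The number of fixed points changes by a bounded amount. A preimage is determined by its unoriented edges near $B$ and the orientations of boundedly many cycles. Hence $\P_L(T\tau\in A)\le C\,\P_L(\tau\in A)$ for every cylinder event $A$ and all large $L$, with $C$ depending only on $B$ and $\lambda$. The inequality passes to the limit and then to all events, which proves the claim.

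Suppose that $\P(N_+\ge3)>0$. Then some $B$ meets three infinite $+$ clusters with positive probability. On this event $T\tau$ has a cluster with three infinite components outside $B$, contradicting (F2). If $\P(N_+=2)>0$, then for some $B$ the map $T$ changes the invariant variable $N_+$ from $2$ to $1$ with positive probability. This contradicts (F1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nn}]
Let $\cD\in\cI$ be the event that there is exactly one line, and suppose that $\P(\cD)>0$. On $\cD$, let $\mathcal L$ be the set of faces to the left of the line. A finite cycle surrounding a face $f$ must cross any given dual path from $f$ to the line, so there are finitely many such cycles. We can therefore normalize the height function, in a way that commutes with translations, by
$$
H(f)=1_{f\in\mathcal L}+G(f),\qquad G(f)=\sum_{\gamma\text{ finite, surrounding }f}\sigma_\gamma .
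$$
Here $\sigma_\gamma=1$ if $\gamma$ is anticlockwise and $\sigma_\gamma=-1$ otherwise.

Let $f_0,f_1$ be adjacent faces. They represent the two orbits of faces under colour-preserving translations. Let $\Phi_R(t)$ be the average of $e^{itH(f)}$ over the faces in $[-R,R]^2$. By the ergodic theorem, almost surely on $\cD$,
$$
\Phi_R(t)\to\Phi(t)=e^{it}u(t)+v(t),
$$
where
$$
u(t)=\frac12\sum_{j=0}^1\E\big(1_{f_j\in\mathcal L}\,e^{itG(f_j)}\mid\cI\big),\qquad
v(t)=\frac12\sum_{j=0}^1\E\big(1_{f_j\notin\mathcal L}\,e^{itG(f_j)}\mid\cI\big).
$$
Both $\mathcal L$ and its complement are nonempty, so invariance gives $u(0),v(0)>0$ almost surely on $\cD$.

Reversing a prescribed finite family of finite cycles, on the event that they are present, preserves $\P_L$ and hence $\P$. Partitioning $\cD$ according to the family of cycles surrounding $f_j$, we see that reversing all of them preserves $\P$ on $\cD$. This operation changes the sign of $G(f_j)$ and leaves $\mathcal L$ unchanged. By (F1) it also leaves invariant variables unchanged. So $u(t)$ and $v(t)$ are real.

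Put $t_k=2\pi/k$. By dominated convergence, $u(t_k)\to u(0)$ and $v(t_k)\to v(0)$, so almost surely on $\cD$ both are positive for all large $k$. For such $k$, the number $\Phi(t_k)$ is nonzero and has argument strictly between $0$ and $2\pi/k$. Therefore
\begin{equation}\label{eq:notpositive}
\Phi(t_k)^k\notin[0,\infty)\quad\text{for all large $k$, almost surely on }\cD .
\end{equation}

On the other hand, fix $k$ and faces $f^{1},\dots,f^{k}$. As $H(f_0)$ is an integer,
$$
\exp\Big(it_k\sum_{j=1}^kH(f^{j})\Big)=\exp\Big(it_k\sum_{j=1}^k\big(H(f^{j})-H(f_0)\big)\Big).
$$
The last sum is a fixed finite linear combination of the variables $1_{e\in M}-1_{e\in M'}$, with real coefficients. So the right side has the form $g(M)\overline{g(M')}$, and its conditional expectation given $\cI$ is nonnegative by Lemma \ref{lem:positive}. Averaging over the $k$ faces gives $\E(\Phi_R(t_k)^k\mid\cI)\in[0,\infty)$ on $\cD$. Now let $R\to\infty$. Since $\Phi(t_k)$ is $\cI$-measurable, we obtain $\Phi(t_k)^k\in[0,\infty)$ for every $k$, almost surely on $\cD$. This contradicts \eqref{eq:notpositive}. Hence $\P(\cD)=0$, and by Lemma \ref{lem:oneline} there is no line.
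\end{proof}

The argument of $\Phi(t_k)^k$ serves as a height offset in the sense of Sheffield \cite{She}. In this form it requires no moment bound on $H$.

\section{Extensions and open questions}
Our first proof uses complete positivity, and the second uses that cycles do not cross. We expect that neither is needed for the conclusion.

\begin{conjecture}
Let $w:\Z^2\to[0,\infty)$ be symmetric, with $w(0)>0$ and $\sum_z|z|^2w(z)<\infty$. Then every limit of the random permutations of $\T_L$ with weight $w_L$ has only finite cycles.
\end{conjecture}

Thinning does not reach $\theta<1$. Our methods also do not cover the interchange process, or the Bose gas in which whole trajectories interact, since the weights of these models are not of the form \eqref{eq:model}. Finally, it would be interesting to complement Theorem \ref{thm:main} with a polynomial lower bound for small $\alpha$, which would establish the transition observed in \cite{Betz}.

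\end{document}
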